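\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Tt}{\tilde{T}}
\newcommand{\Gal}{\mathop{\rm Gal}}
\newcommand{\Mod}{\mathop{\rm Mod}}
\newcommand{\Aut}{\mathop{\rm Aut}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Hurwitz monodromy and bounded ramification]{Hurwitz monodromy and
number fields with bounded ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are infinitely many number fields unramified outside
$\{2,3,5,7,11,19\}$ whose Galois group is the alternating or symmetric group
on the degree. This answers a question of Malle and Roberts. Roberts and
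Venkatesh conjectured the same for every finite set of primes containing the
prime divisors of the order of a nonabelian finite simple group $T$. For each
$T$ we prove this for all but finitely many such sets. The fields are fibers
of Hurwitz covers of $\PP^1-\{0,1,\infty\}$, and the main step is a Hilbert
irreducibility theorem in which one rational point serves infinitely many
covers. We also prove Roberts's analogous conjecture for Belyi maps, with no
exceptions.
\end{abstract}

\maketitle

A number field of degree $m$ is called \emph{full} if the Galois group of its
normal closure is $A_m$ or $S_m$. For a finite set $P$ of primes, let $F_P(m)$
be the number of isomorphism classes of full fields of degree $m$ that are
unramified at all primes outside $P$. This number is finite by Hermite's
theorem. Malle and Roberts \cite{MR} asked whether $\sum_mF_P(m)$ can be
infinite. Bhargava's mass heuristic predicts that it cannot, and this was
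conjectured in \cite{R1}. We show that it can.

\begin{theorem}
\label{thm-six}
If $P$ contains $2$, $3$, $5$, $7$, $11$ and $19$, then the sequence $F_P(m)$
is unbounded. In particular, there are infinitely many full number fields
unramified outside these six primes.
\end{theorem}

Roberts and Venkatesh \cite{RV} predicted a result of this kind from the
monodromy of Hurwitz spaces. For simply branched covers of $\PP^1$ of degree
$3$ or $4$ the monodromy group is assembled from symplectic groups; see
Eisenbud, Elkies, Harris and Speiser \cite{EEHS} and Allcock and Hall
\cite{AH}. For covers with a nonabelian simple Galois group $T$ and many
branch points, Roberts and Venkatesh showed that it is alternating or
symmetric. These Hurwitz spaces have good reduction outside the set $P_T$ of
prime divisors of $|T|$, however large their degree. They conjectured that
there are infinitely many full fields unramified outside $P$ whenever $P$
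contains some $P_T$. A sharper form of the conjecture says that $F_P(m)$ is
unbounded; see \cite{R2}, which gives much numerical evidence. The difficulty
is specialization. Each Hurwitz space has essentially only finitely many
$P$-integral fibers, and Hilbert's irreducibility theorem says nothing about
them. As far as we know, the conjecture was open for every $P$.

\begin{remark}
The six primes above form $P_T$ for Janko's group $T=J_1$. They also lie in
$P_T$ when $T$ is $A_n$ with $n\geq19$, or any group of Lie type of
sufficiently large rank. So theorem~\ref{thm-six} proves the sharper
conjecture for all of these groups.
\end{remark}

For an arbitrary $T$, one more prime is enough, provided that it is large. Let
$d$ be the least degree of a faithful permutation representation of $T$, let
$d_p$ be the largest power of $p$ not exceeding $d$, and set
\begin{equation}
\label{eq-kappa}
\kappa=\kappa(T):=\prod_{p\in P_T}d_p^2\,p^{2/(p-1)}.
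\end{equation}
For example, $\kappa(A_5)=43200\sqrt5<10^5$.

\begin{theorem}
\label{thm-almost-all}
Let $T$ be a nonabelian finite simple group and $\ell\geq4\kappa(T)^2$ a
prime. Then there are infinitely many full number fields unramified outside
$P_T\cup\{\ell\}$. Hence $\sum_mF_P(m)=\infty$ for all but finitely many of
the finite sets $P$ containing $P_T$.
\end{theorem}

\noindent{\bf Question.\ }{\it Does this hold for $P=\{2,3,5\}$?\/} Our method
needs at least one prime outside $P_T$, so this case of the conjecture remains
open.

\medskip
Roberts \cite{R3} made the analogous conjecture for Belyi maps, and here we
need no extra primes. Write $U$ for $\PP^1-\{0,1,\infty\}$. Let $B_P(m)$ be
the number of degree $m$ covers of $U_\C$, up to isomorphism, that have
monodromy group $A_m$ or $S_m$ and come from finite \'etale covers of $U$ over
$\Z[1/P]$.

\begin{theorem}
\label{thm-belyi}
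If $P$ contains $P_T$ for some nonabelian finite simple group $T$, then the
sequence $B_P(m)$ is unbounded.
\end{theorem}

In section~\ref{sec-belyi} we construct these Belyi maps. They come from the
Kodaira--Parshin construction, that is, from covers of a curve with one moving
branch point, applied to quotients of Fermat curves. The computation of their
monodromy follows Dunfield and Thurston \cite[sec.~7]{DT} and \cite{RV}, and
like theirs it uses the classification of finite simple groups. The passage
from the mapping class group to its point-pushing subgroup is as in
\cite[sec.~8]{LV}.

In section~\ref{sec-fields} we specialize. If the Galois group of the fiber
over $t\in U(\Q)$ is smaller than the monodromy group, then some irrational
algebraic function has rational Taylor coefficients at $t$. At each place of
$\Q$ we continue this function to a region that does not shrink as the degree
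of the cover grows. At the primes in $P_T$ this is possible because moving a
branch point is a local operation. At the other primes the region may even
contain branch points of the Belyi map, because the local Galois group
accounts for all the monodromy there. For suitable $t$ the regions are so
large that the function must be rational. Rationality criteria and potential
theory were applied to fundamental groups of arithmetic surfaces by Harbater
\cite{Ha}, Ihara \cite{Ih} and Bost \cite{Bo}. Our theorem~\ref{thm-special}
is a Lefschetz theorem in their spirit, for covers with wild bad reduction.

\section{Proof of theorem~\ref{thm-belyi}}
\label{sec-belyi}

Fix a nonabelian finite simple group $T$, and let $\Tt$ be its universal
central extension. The first lemma will single out a Hurwitz space defined
over $\Q$.

\begin{lemma}
\label{lem-tau}
There is an element $\tau\in\Tt$ that maps to an involution of $T$ and is
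conjugate to every generator of $\langle\tau\rangle$.
\end{lemma}

\begin{proof}
By the odd order theorem and Glauberman's $Z^*$-theorem \cite{Gl}, $T$
contains two distinct commuting involutions that are conjugate. Choose
conjugate lifts $u,v\in\Tt$ of them and put $\tau=u^{-1}v$. Since $u^2=v^2$ is
central, $u$ inverts $\tau$. Then $\tau^2$ is both central and inverted, so
$\tau^4=1$. Therefore the only generators of $\langle\tau\rangle$ are
$\tau^{\pm1}$.
\end{proof}

Let $C$ be a smooth connected projective curve of genus $g$ over an
algebraically closed field of characteristic $0$, and let $x\in C$. Consider
the surjections $\pi_1(C-x)\to T$ that lift to a homomorphism to $\Tt$
carrying an inertia group at $x$ onto $\langle\tau\rangle$. We write $X(C,x)$
for the set of their kernels. Its members may be regarded as Galois covers of
$C$ with group $T$, branched only over $x$ and with ramification index $2$
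there. The definition does not involve a generator of the inertia group, so it
is compatible with field automorphisms.

These sets vary well in families. Take a smooth proper curve with a section,
over an integral normal base $S$ of generic characteristic $0$ on which $|T|$
is invertible. The isomorphism classes of $T$-torsors on the punctured
geometric fibers form a finite \'etale $S$-scheme, compatibly with base change
\cite[XIII, cor.~2.9]{SGA}. Dividing by $\Aut T$ and discarding some
components gives a finite \'etale $S$-scheme whose geometric fibers in
characteristic $0$ are the sets $X(C,x)$. We call it the \emph{Hurwitz cover}
of the family. For the family $C\times C\to C$ with its diagonal section, we
denote it by $\cH_C\to C$.

\begin{lemma}
\label{lem-full}
The number $m=|X(C,x)|$ depends only on $g$, and tends to infinity with $g$.
For a complex curve $C$ of sufficiently large genus, the following hold.
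\begin{enumerate}
\item If $\alpha,\beta\subset C-x$ are disjoint simple closed curves that are
independent in $H_1(C)$, then some member of $X(C,x)$ contains $\alpha$ but
not $\beta$.
\item The monodromy group of $\cH_C\to C$ contains $A_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose standard free generators $a_1,b_1,\dots,a_g,b_g$ of $\pi_1(C-x)$, so
that $\prod[a_i,b_i]$ is a loop around $x$. Given a surjection $\psi$ from
this group to a finite perfect group $G$, lift it to the universal central
extension of $G$, and let $\partial\psi$ be the image of $\prod[a_i,b_i]$.
This is independent of the lift. By lemma~\ref{lem-tau}, $X(C,x)$ consists of
the kernels of the surjections $\psi$ to $T$ with $\partial\psi=\tau$. So $m$
depends only on $g$.

Write $\tau$ as a product of $g_0$ commutators, and use them to define $\psi$
on the last $g_0$ handles. On the other handles put $\psi(b_i)=1$, and let the
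$\psi(a_i)$ be any elements that generate $T$. This shows that $m\to\infty$.
It also proves (1), because the generators can be chosen with $a_1$ and $a_2$
freely homotopic to $\alpha$ and $\beta$.

For (2) we use the genus stabilization theorem of Catanese, L\"onne and
Perroni \cite{CLP}, which extends \cite[sec.~6]{DT} to branched covers. For a
perfect group and one branch point, their homological invariant is determined
by $\partial\psi$, and the theorem reads as follows. If $g$ is large in terms
of $G$, and $\psi,\psi'$ are surjections to $G$ with
$\partial\psi=\partial\psi'$, then some element of the mapping class group
$\Mod(C,x)$ carries $\ker\psi$ to $\ker\psi'$.

Since $T$ is nonabelian and simple, any six distinct members of $X(C,x)$ give
a surjection $\psi$ to $T^6$ with $\partial\psi=(\tau,\dots,\tau)$. They can
be recovered from $\ker\psi$ as the maximal normal subgroups containing it. So
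for large $g$ the group $\Mod(C,x)$ is transitive on the six-element subsets
of $X(C,x)$. By the Livingstone--Wagner theorem and the classification of
multiply transitive groups \cite[secs.~9.4 and 7.3]{DM}, it acts as $A_m$ or
$S_m$.

The monodromy group of $\cH_C\to C$ is the image of the point-pushing subgroup
$\pi_1(C,x)$. This is normal in $\Mod(C,x)$, so it is enough to show that it
acts nontrivially. By (1), some $\Lambda\in X(C,x)$ contains a nonseparating
simple closed curve $\alpha$. Push $x$ around a simple loop that crosses
$\alpha$ once. This replaces $\alpha$ by its product with a loop around $x$,
which is not in $\Lambda$. So $\Lambda$ is moved.
\end{proof}

The cover $\cH_C$ is canonically attached to $C$, so it descends to any
quotient of $C$. We exploit this as follows. Let $\ell$ be an odd prime, $w>1$
a power of $\ell$, and $j$ a positive integer with $\ell\nmid j(j+1)$. Put
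\[
f_j(s):=\frac{(j+1)^{j+1}}{j^j}\,s(1-s)^j,\qquad s_j:=\frac1{j+1}.
\]
The constant is chosen so that $f_j$ takes the value $1$ at its critical point
$s_j$. Let $C_j$ be the smooth projective curve over $\Q$ with equation
$y^w=f_j(s)$. It is a cyclic cover of the $s$-line, totally ramified over the
three \emph{cusps} $0$, $1$ and $\infty$, and its genus is $(w-1)/2$.

To a point $s\in U$ we attach the smooth projective curve
\[
y'^{\,w}=f_j(s')/f_j(s),\qquad\text{with marked point }(s',y')=(s,1).
\]
The constant in $f_j$ cancels, so this is a smooth family of pointed curves
over $U_{\Z[1/\ell]}$. Let $X_j\to U$ be its Hurwitz cover; we suppress $w$
from the notation. It is finite \'etale over $U_{\Z[1/(\ell|T|)]}$.

If we pull the family back to $C_j$ minus the cusps, then
$(s',y')\mapsto(s',yy')$ identifies it with the constant curve $C_j$, marked
by the diagonal section. Therefore, over $\Q$ and away from the cusps,
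\begin{equation}
\label{eq-pullback}
X_j\times_UC_j\cong\cH_{C_j}.
\end{equation}
This has two consequences. The ramification indices of $X_j$ over the cusps
divide $w$, because $\cH_{C_j}$ is \'etale over all of $C_j$. And for large
$w$ the geometric monodromy group of $X_j$ contains $A_m$, by
lemma~\ref{lem-full}. The degree $m$ depends on $w$ but not on $j$.

\begin{lemma}
\label{lem-independent}
Fix $j\neq k$. For all large $w$, the geometric monodromy group of
$X_j\amalg X_k\to U$ contains $A_m\times A_m$.
\end{lemma}

\begin{proof}
Take $1/2$ as base point. Let $\gamma_0$ and $\gamma_1$ be the loops that
follow the real axis almost to $0$ or $1$, circle that point once, and return.
The preimage of $[0,1]$ in $C_j$ is a graph with two vertices and $w$ edges
$e_i$, $i\in\Z/w$. Its complement is a disc, and its first homology is that of
$C_j$. We number the edges so that lifts of $\gamma_0$ and $\gamma_1$ lead
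from $e_i$ to $e_{i+1}$ and $e_{i+j}$ respectively. The marked point $x$ is
the point of $e_0$ over $1/2$.

The lift of $\delta_j:=\gamma_0^j\gamma_1^{-1}$ starting on $e_i$ is closed.
After backtracking is removed it is a simple closed curve $\alpha_i$, made of
most of $e_i$, most of $e_{i+j}$, and a short arc near each vertex. So
$\delta_j$ acts by pushing $x$ around the simple loop $\alpha_0$. This mapping
class is the ratio of two commuting Dehn twists. The $|T|$th power of a Dehn
twist fixes every homomorphism to $T$ up to conjugacy, so $\delta_j^{|T|}$
acts trivially on the fiber of $X_j$.

Now let $n>j$ be a fixed multiple of $|T|$. By the previous paragraph,
$\eta:=\delta_k^n$ acts trivially on the fiber of $X_k$. We claim that it acts
nontrivially on the fiber of $X_j$. Its lift to $C_j$ starting at $x$ ends on
$e_r$, where $r=n(k-j)$. Its monodromy is a homeomorphism supported near this
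path, followed by the deck transformation $e_i\mapsto e_{i-r}$. When $w$ is
large and $i=(w-1)/2$, the path misses $\alpha_i$, so $\eta$ carries
$\alpha_i$ to $\alpha_{i-r}$. Since $j<|r|<w-j$, these two curves are disjoint
and independent in homology. The claim follows from lemma~\ref{lem-full}(1).

The elements acting trivially on the fiber of $X_k$ thus induce a nontrivial
normal subgroup of the monodromy group of $X_j$, and such a subgroup contains
$A_m$. The same holds with $j$ and $k$ exchanged.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-belyi}:]
Let $\ell$ be an odd prime in $P_T$, and take any finite number of values
$j\equiv1\pmod\ell$. The covers $X_j$ are finite \'etale over $U_{\Z[1/P]}$.
For large $w$ they have a common degree $m$ and monodromy group $A_m$ or
$S_m$. By lemma~\ref{lem-independent} no two of them are isomorphic.
\end{proof}

\section{Proof of theorems~\ref{thm-six} and \ref{thm-almost-all}}
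\label{sec-fields}

We keep the notation of section~\ref{sec-belyi}, but now we suppose that
$\ell\nmid|T|$. Both theorems follow from the next result. Its point is that
the size condition (a) does not involve $w$.

\begin{theorem}
\label{thm-special}
Let $J$ be a nonempty finite set of positive integers $j$ with
$\ell\nmid j(j+1)$, all congruent modulo $\ell$. Let $t=a/b\in U(\Q)$ be in
lowest terms, and put $c=a-b$. Let $H=\max(|a|,|b|,|c|)$, and let $N$ be the
largest divisor of $abc$ prime to $|T|$. Assume that
\begin{enumerate}
\item[(a)] $N\sqrt\ell\geq\kappa H$;
\item[(b)] every prime $q\neq\ell$ dividing $N$ has exponent in $N$ prime to
$\ell$;
\item[(c)] whenever a product $\prod_{j\in J}f_j(t)^{n_j}$ is a $w$th power in
$\Q_\ell$, both $\sum n_j$ and $\sum jn_j$ are divisible by $w$.
\end{enumerate}
Then $\Gal(\bar\Q/\Q)$ and $\pi_1(U_\Q,t)$ induce the same group of
permutations on the fiber of $\coprod_{j\in J}X_j$ over $t$.
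\end{theorem}

The proof needs four lemmas on $p$-adic analytic covers. We normalize
$|p|_p=1/p$, and say that a cover \emph{splits} if it is a disjoint union of
copies of the base. We use the following facts about Galois covers of degree
prime to $p$ over $\C_p$ \cite[sec.~6.3]{Be}. Over a disc they split. Over an
annulus or punctured disc, the connected ones are obtained by extracting a
root of the coordinate.

The first lemma is due to Dwork and Robba \cite{DR}. We include a proof
because the constant matters.

\begin{lemma}
\label{lem-DR}
A finite \'etale cover of degree $d$ of the disc $|u|<1$ over $\C_p$ splits
over the disc $|u|<\theta_p$, where $\theta_p:=d_p^{-1}p^{-1/(p-1)}$.
\end{lemma}

\begin{proof}
By shrinking and rescaling we may assume that the cover is defined over the
closed unit disc. Let $A$ be its affinoid algebra. Since the cover is \'etale,
$\partial=d/du$ extends to $A$. It is enough to show that $\partial$ has
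operator norm at most $d_p$ for the supremum norm. For then the $n$th Taylor
coefficient of any $h\in A$, at any point over $u=0$, is bounded by
$\|h\|\,d_p^n/|n!|\leq\|h\|\,\theta_p^{-n}$. So Taylor expansion gives a
section through that point over $|u|<\theta_p$.

Let $K$ be the completion of $\C_p(u)$ for the Gauss norm. Extending scalars
from the Tate algebra to $K$ turns $A$ into a product of fields $L$ of degree
at most $d$ over $K$, and the supremum norm is the maximum of their absolute
values. The field $K$ is stable \cite[5.3.2]{BGR} and has divisible value
group, so $[L:K]$ equals the residue degree. Every finite extension of
$\bar{\mathbb F}_p(u)$ is simple. Therefore $\cO_L=\cO_K[v]$ for some $v$, with
minimal polynomial $F$, say.

Choose $\lambda\in\C_p$ with $|\lambda|=|F'(v)|$. By Euler's formula the trace
maps $F'(v)^{-1}\cO_L$ into $\cO_K$. Applying this to $1/\lambda$ gives
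\[
|F'(v)|\geq\bigl|[L:K]\bigr|_p\geq1/d_p.
\]
Since $\partial$ preserves $\cO_K$, differentiating $F(v)=0$ gives
$|\partial v|\leq d_p$. So $\partial$ has norm at most $d_p$ on each $L$.
\end{proof}

The cover $\cH_C$ has enormous degree, so it would be useless to apply this
lemma to it directly. We apply it instead to the covers that $\cH_C$
parameterizes. Put $r_p=|4|_p\,\theta_p^2$ for $p\in P_T$, and $r_p=1$ for all
other primes. Since $2\in P_T$, \eqref{eq-kappa} gives
\begin{equation}
\label{eq-product}
\prod_pr_p^{-1}=4\kappa.
\end{equation}

\begin{lemma}
\label{lem-patch}
Let $C$ be a smooth connected projective curve over $\C_p$, and let
$\{|\sigma|<1\}$ be an open disc in $C$. Then $\cH_C$ splits over the disc
$|\sigma|<r_p$.
\end{lemma}

\begin{proof}
Let $Z\to C$ be a $T$-cover representing a point of $\cH_C$ over $\sigma=0$.
Put $\theta=\theta_p$ if $p\in P_T$, and $\theta=1$ otherwise. The normalized
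pullback of $Z$ under $\sigma=u^2$ is \'etale over $|u|<1$, and it splits over
$|u|<\theta$. For $p\in P_T$ this follows from lemma~\ref{lem-DR}, applied to
the cover associated with a faithful action of $T$ on $d$ points. For other
$p$ it holds because $p\nmid|T|$. So over $|\sigma|<\theta^2$, the cover $Z$
is induced from the double cover $\sqrt\sigma$ by an embedding $\Z/2\to T$.

Choose $\rho<\theta^2$ and $\rho'<|4|_p\,\rho$ in $|\C_p^*|$, and let $S$ be
the disc $|\sigma_0|\leq\rho'$. On $\{|\sigma|=\rho\}\times S$ the binomial
series for $\sqrt{1-\sigma_0/\sigma}$ converges, so it identifies the double
covers $\sqrt\sigma$ and $\sqrt{\sigma-\sigma_0}$. We use this to glue two
$T$-covers. One is the cover of $\{|\sigma|\leq\rho\}\times S$ induced from
$\sqrt{\sigma-\sigma_0}$. The other is the restriction of $Z\times S$ to the
complement of $\{|\sigma|<\rho\}\times S$.

The result is a finite $T$-cover of $C\times S$, branched only along
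$\sigma=\sigma_0$. It is algebraic over $\cO(S)$ by relative GAGA \cite{Ko}.
So it defines a section of $\cH_C$ over $S$ passing through $Z$. The point $Z$
was arbitrary, and $\rho'$ may be taken as close to $r_p$ as we like.
\end{proof}

At the prime $\ell$ the curve $C_j$ contains a very large disc. The geometry
behind this is the stable reduction of Fermat quotients, found by Coleman and
McCallum \cite{CMc}. Put
\[
\epsilon:=\ell^{-\ell/(2\ell-2)},\qquad
\Omega:=\PP^1-\{|s-s_j|_\ell\leq\epsilon\}.
\]
We have $\ell^{-1}<\epsilon<\ell^{-1/2}$. So $\Omega$ depends only on $j$
modulo $\ell$, and it is an open disc containing all three cusps.

\begin{lemma}
\label{lem-ell}
There is a finite tamely ramified extension $K$ of $\Q_\ell(\mu_w)$ such that,
over $K$, the cover $\cH_{C_j}$ splits over the preimage $\tilde\Omega$ of
$\Omega$ in $C_j$.
\end{lemma}

\begin{proof}
The polynomial $f_j$ has $\ell$-integral coefficients, and
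\[
f_j(s)=1-\frac{(j+1)^3}{2j}(s-s_j)^2+\cdots,
\]
where the displayed coefficient is a unit. So after an unramified extension
the disc $|s-s_j|<1$ has a coordinate $\xi$ with $f_j=1+\xi^2$ and
$|\xi|=|s-s_j|$. The preimage $W$ of this disc in $C_j$ is thereby identified
with the part $|\xi|<1$ of the hyperelliptic curve
\[
E:\quad\xi^2=y^w-1.
\]

We first work over $\C_\ell$. The largest value of $|\zeta-1|$ for
$\zeta\in\mu_w$ is $\rho:=\epsilon^{2/w}$. So the part $|\xi|>\epsilon$ of
$E$, including the point $\infty$, is the part $|y-1|>\rho$. There
$(y^w-1)/(y-1)^w$ differs from $1$ by less than $1$, so it is the square of a
function of $y$. As $w$ is odd, this part of $E$ is an open disc with
coordinate $(y-1)^{-1/2}$. It meets $W$ in a collar, by which we mean the
complement of a smaller closed disc. In particular $W\cap\tilde\Omega$ is an
annulus.

Now $C_j$ is the union of $W$ and $\tilde\Omega$ along this annulus. Capping
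each piece with a disc gives two connected projective curves whose genera add
up to that of $C_j$; see \cite[sec.~2]{CMu}. Capping $W$ gives $E$, which
already has genus $(w-1)/2$. So capping $\tilde\Omega$ gives $\PP^1$. Hence
$\tilde\Omega$ is an open disc and $W\cap\tilde\Omega$ is a collar in it. By
lemma~\ref{lem-patch}, $\cH_{C_j}$ splits over $\tilde\Omega$ after extending
scalars to $\C_\ell$.

It remains to find the field of definition. Let $o\in\tilde\Omega-W$ be the
rational point over $s=0$. It is enough to find $K$ over which all points of
$\cH_{C_j}$ above $o$ are rational. Since $\ell\nmid|T|$, restriction from a
disc punctured at its center to a collar is an equivalence on $T$-torsors. By
gluing and GAGA, the $T$-torsors on $C_j-o$, on $W$ and on $E-\infty$
therefore correspond bijectively. The bijections are given by restriction to
$W$, so they commute with the Galois action.

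The curve $E-\infty$ belongs to the family $\xi^2=\prod_{i=1}^w(y-y_i)$ over
the $\Z_\ell$-scheme $S$ of $w$-tuples of distinct points of the affine line.
It lies over a $\Q_\ell(\mu_w)$-point of $S$. The $T$-torsors on the fibers
form a finite \'etale cover of $S$. The scheme
$S\cong\mathbb G_a\times\mathbb G_m\times M_{0,w+1}$ is the complement of a
relative normal crossings divisor in a smooth proper $\Z_\ell$-scheme. By
Abhyankar's lemma \cite[XIII, sec.~5]{SGA}, \'etale locally on this
compactification the cover is split by extracting roots, of order prime to
$\ell$, of the equations of the boundary. So its fiber over any
$\Q_\ell(\mu_w)$-point is split by a tamely ramified extension.
\end{proof}

The last lemma lets us descend sections from $C_j$ to the $s$-line.

\begin{lemma}
\label{lem-kummer}
Let $K$ be a finite extension of $\Q_p$ containing $\mu_w$, let $D$ be a
connected analytic curve over $K$, and let $t\in D(K)$. Suppose that a finite
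\'etale cover $Y\to D$ splits after adjoining $w$th roots of invertible
functions $h_1,\dots,h_n$. Suppose also that every monomial in the $h_i$ whose
value at $t$ is a $w$th power in $K$ is a $w$th power on $D$. Then every
$K$-point of $Y$ over $t$ lies on a section over $D$.
\end{lemma}

\begin{proof}
The monodromy of $Y$ factors through the image of the Kummer homomorphism
$\pi_1(D,t)\to\mu_w^n$. The second hypothesis says that a character of
$\mu_w^n$ trivial on the image of $\Gal(\bar K/K)$ is trivial on the image of
$\pi_1(D,t)$. So these images are equal, and a point of the fiber fixed by
$\Gal(\bar K/K)$ is fixed by $\pi_1(D,t)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-special}:]
Write $X=\coprod_{j\in J}X_j$. Let $G$ be the group induced by $\pi_1(U_\Q,t)$
on the fiber over $t$, and $M$ the subgroup induced by $\Gal(\bar\Q/\Q)$. The
$G$-set $G/M$ defines a connected cover $Y\to U_\Q$, with a rational point
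$t'$ over $t$. Any base change that splits $X$ also splits $Y$. We must show
that $Y=U$.

First we choose a coordinate. For $j\in J$ we have $t\not\equiv s_j$ modulo
$\ell$. Otherwise $f_j(t)\equiv1\pmod{\ell^2}$ would be an $\ell$th power in
$\Q_\ell$, contrary to (c). Define $z$ by
\[
s=\frac{az+a'}{bz+b'},\qquad a',b'\in\Z,\quad ab'-a'b=1,
\]
so that $z(t)=\infty$. After adding an integer to $z$ we may suppose that
$z(s_j)\equiv0\pmod\ell$. Then $\Omega$ is the disc $|z|_\ell>\epsilon$. The
cusps are at
\begin{equation}
\label{eq-cusps}
z=-a'/a,\qquad z=-(a'-b')/c,\qquad z=-b'/b,
\end{equation}
and their mutual differences are $\pm1/ab$, $\pm1/ac$ and $\pm1/bc$.

Choose a generator $\varphi$ of the field $\Q(Y)$ over $\Q(z)$ that is
integral over $\Z[1/z]$. Expand it at $t'$ as
\[
\varphi=\sum_{n\geq0}\varphi_nz^{-n},\qquad\varphi_n\in\Q.
\]
Suppose that $t'$ lies on a $p$-adic analytic section of $Y$ over the disc
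$|z|_p>R_p$, with any cusps removed. By integrality $\varphi$ is bounded on
this section, so it extends across the cusps, and $|\varphi_n|_p=O(R_p^n)$. If
$R_p=1$ then $\varphi$ is bounded by $1$, so all $\varphi_n$ lie in $\Z_p$. We
now find such a section for every prime.

\smallskip
\emph{Primes $q\nmid\ell|T|$.} We claim that $R_q=1$ works. The disc $|z|_q>1$
is the residue disc of $t$, and $X$ is finite \'etale over $U_{\Z_q}$. If
$q\nmid abc$ then $X$ splits over this disc after an unramified extension. If
$q\mid abc$ then the disc contains one cusp, at which one of the functions
$h=s$, $1-s$, $1/s$ vanishes. The ramification indices of $X$ divide $w$. So
by Abhyankar's lemma, $X$ is split over the punctured disc by $h^{1/w}$ and a
finite unramified extension of $\Q_q$, which we take to contain $\mu_w$. The
valuation of $h(t)$ is prime to $w$ by (b), so lemma~\ref{lem-kummer} applies.

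\smallskip
\emph{Primes $p\in P_T$.} By \eqref{eq-cusps}, the disc $|z|_p>|abc|_p^{-1}$
contains no cusp. Since $p\nmid w$, over $\C_p$ it lifts isomorphically to a
disc in each $C_j$. By \eqref{eq-pullback} and lemma~\ref{lem-patch} we may
take $R_p=r_p^{-1}|abc|_p^{-1}$.

\smallskip
\emph{The prime $\ell$.} We claim that $R_\ell=\epsilon$ works. Choose $K$ as
in lemma~\ref{lem-ell}, for all $j\in J$ at once. By \eqref{eq-pullback},
adjoining $w$th roots of the $f_j$ splits $X$ over $(\Omega\cap U)_K$. Let
$h=\prod f_j^{n_j}$, and suppose that $h(t)$ is a $w$th power in $K$.

The degree of $K\Q_\ell^{\rm ab}$ over $\Q_\ell^{\rm ab}$ is prime to $\ell$,
so $h(t)$ is a $w$th power in $\Q_\ell^{\rm ab}$. The abelian group
$\Gal(\Q_\ell^{\rm ab}/\Q_\ell)$ has an element acting on $\mu_w$ by
inversion, and $w$ is odd, so its first cohomology with coefficients in
$\mu_w$ vanishes. Therefore $h(t)$ is a $w$th power in $\Q_\ell$. By (c), $h$
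is a constant times a $w$th power in $\Q(s)$, and evaluating at $t$ shows that
the constant is a $w$th power in $\Q_\ell$. So lemma~\ref{lem-kummer} applies
again.

\smallskip
\emph{The real place.} The cusps \eqref{eq-cusps} span a real interval $I$ of
length $H/|abc|$. Its complement in $\PP^1(\C)$ is simply connected, so the
series $\varphi$ continues holomorphically to the complement of $I\cup\{0\}$.
This compact set has transfinite diameter $R_\infty:=H/(4|abc|)$.

\smallskip
We finish with the P\'olya--Bertrandias argument \cite[ch.~5]{Am}. Consider
the Hankel determinants $\Delta_n=\det(\varphi_{i+k+1})_{0\leq i,k<n}$. They
are $q$-integral for all $q\nmid\ell|T|$. At each of the finitely many
remaining places $v$ we have
\[
\limsup_{n\to\infty}|\Delta_n|_v^{1/n^2}\leq R_v.
\]
For finite $v$ this follows by expanding the determinant, and for $v=\infty$
it is P\'olya's inequality \cite{Po}. By \eqref{eq-product} and (a),
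\[
\prod_vR_v
=\frac{H}{4|abc|}\cdot\frac{4\kappa|abc|}{N}\cdot\epsilon
=\frac{\kappa H\epsilon}{N}<1.
\]
The product formula now forces $\Delta_n=0$ for all large $n$. By Kronecker's
criterion, $\varphi\in\Q(z)$. Since $\varphi$ generates $\Q(Y)$, this means
that $Y=U$.
\end{proof}

The fiber of $X_j$ over $t$ is the spectrum of an \'etale $\Q$-algebra of
degree $m$, unramified at the primes not dividing $abc\,\ell\,|T|$. When
theorem~\ref{thm-special} applies and $w$ is large, its Galois group contains
$A_m$, so it is a full number field. All that remains is to choose $t$.

\begin{proof}[Proof of theorem~\ref{thm-almost-all}:]
The bound on $\ell$ implies that $\ell>3$ and $\ell\notin P_T$. Take $t=2$, so
that $abc=2$, $H=2$ and $N=1$. Then (a) is our hypothesis on $\ell$, and (b)
is vacuous. For $J=\{j\}$, condition (c) holds for every $w$ provided that
\[
f_j(2)=(-1)^j\,2\,(j+1)^{j+1}/j^j
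\]
is not an $\ell$th power in $\Q_\ell$.

Suppose that it is an $\ell$th power for each of $j=1,\dots,\ell-2$. Since
$f_1(2)=-8$, the number $2$ is an $\ell$th power. Multiplying the $f_j(2)$
together then shows that $(\ell-1)^{\ell-1}$ is an $\ell$th power. This is
impossible, since it is congruent to $1+\ell$ modulo $\ell^2$. So some $j$
satisfies (c). Letting $w\to\infty$ gives full fields of unbounded degree, all
unramified outside $P_T\cup\{\ell\}$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-six}:]
Take $T=A_5$, $\ell=7$ and $t=7^5/11^4$. The reason for this choice is the
identity
\[
7^5-11^4=2\cdot3\cdot19^2.
\]
We have $H=7^5$ and $N=7^5\cdot11^4\cdot19^2$. So $N/H=5285401>\kappa(A_5)$,
which gives (a). Condition (b) holds because $4$ and $2$ are prime to $7$.

We check (c) for $J=\{j,k\}$, where $j\neq k$ are both congruent to $1$ modulo
$49$. Put $e=j-k$. Then
\[
\frac{f_j(t)}{f_k(t)}
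=\Bigl(\frac{(1-t)(j+1)}{j}\Bigr)^{e}
\Bigl(1+\frac e{k+1}\Bigr)^{k+1}\Bigl(1+\frac ek\Bigr)^{-k}.
\]
The product of the last two factors lies in $1+e^2\Z_7$. The number
$(1-t)(j+1)/j$ is congruent to $2$ modulo $49$, and $2^3=1+7$, so its $7$-adic
logarithm has valuation $1$. Since $49\mid e$, the logarithm of the unit
$f_j(t)/f_k(t)$ has the same valuation as $7e$.

Now suppose that $f_j(t)^{n}f_k(t)^{n'}$ is a $w$th power in $\Q_7$. Both
$f_j(t)$ and $f_k(t)$ have valuation $5$, so $w\mid n+n'$. Then
$(f_j(t)/f_k(t))^n$ is the $w$th power of a unit, so its logarithm is
divisible by $7w$. Therefore $w\mid ne$, and hence $w\mid jn+kn'$. This proves
(c) for every $w$.

Finally, take any finite number of values $j\equiv1\pmod{49}$, and let $w$ be
large. By lemma~\ref{lem-independent} and theorem~\ref{thm-special}, the
Galois group of the fiber of $X_j\amalg X_k$ over $t$ contains
$A_m\times A_m$, for any two of these values. So the fibers of the $X_j$ give
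pairwise nonisomorphic full fields of the same degree $m$, all unramified
outside $\{2,3,5,7,11,19\}$.
\end{proof}

\end{document}
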